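\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbf R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dx}{\,\mathrm d\bar x}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\tM}{\widetilde M}
\newcommand{\tU}{\widetilde U}
\newcommand{\Nt}{|\hskip-0.04cm|\hskip-0.04cm|}
\DeclareMathOperator{\Div}{div}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\step}[2]{\medskip\noindent\textit{Step #1: #2.}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

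\title[Large expanding solutions with soft potentials]{Large expanding solutions of the non-cutoff Boltzmann and Landau equations with soft potentials in the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct global classical solutions of finite mass to the non-cutoff Boltzmann equation with very soft potentials and to the Landau--Coulomb equation in the whole space. The data have finite regularity, decay polynomially, satisfy a polynomial lower bound, and need not be close to a Maxwellian. They may have arbitrary size if they expand fast enough, and the required rate of expansion does not depend on the Knudsen number. We deduce a compressible Euler limit which is uniform for all large times. For potentials with $\gamma<-2$ we also show that the gas relaxes to a local Maxwellian, however small its mass.
\end{abstract}

\maketitle
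\tableofcontents

\section{Introduction}

We study the equation
\begin{equation}\label{eq:main}
\partial_tF+v\cdot\nabla_xF=\frac1\eps Q(F,F),\qquad t\ge0,\quad x,v\in\R^3,
\end{equation}
where $F\ge0$ is a density of particles and $\eps\in(0,\infty)$ is the Knudsen number. Two collision operators are treated together. The first is the Boltzmann operator
$$
Q(f,g)(v)=\int_{\R^3}\int_{\mathbf S^2}|v-v_*|^\gamma b(\cos\phi)\big[f(v_*')g(v')-f(v_*)g(v)\big]\dd\sigma\dd v_*,
$$
in which $v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$ and $\phi\in(0,\pi/2]$ is the angle between $\sigma$ and $v-v_*$. We assume that
\begin{equation}\label{eq:kernel}
\sin\phi\,b(\cos\phi)\approx\phi^{-1-2s},\qquad s\in(0,1),\qquad -1<\gamma+2s<0,\qquad -\tfrac32-s<\gamma\le-1 .
\end{equation}
We also assume the criterion of Imbert, Silvestre and Villani \cite[Theorem 1.2]{ISV}, under which the Fisher information decreases along the spatially homogeneous equation. As shown in \cite{ISV}, it holds for every $b$ if $\gamma\ge-2$, and for every $\gamma$ in \eqref{eq:kernel} if $b$ is subordinate to the heat kernel of the sphere. For the remaining inverse power laws it is checked there numerically.

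The second operator is the Landau operator with Coulomb potential,
$$
Q(f,g)=\Div_v\big(A[f]\nabla_vg-g\Div_vA[f]\big),\qquad A[f]=\frac1{|v|}\Big(\mathrm{Id}-\frac{v\otimes v}{|v|^2}\Big)*f ,
$$
for which we set $\gamma=-3$ and $s=1$.

Given $g=g(v)$, let $M[g]$ be the Maxwellian with the same moments against $\psi=(1,v,|v|^2)$. The standard Maxwellian is denoted by $\mu$, and
$$
L_fh:=Q(f,h)+Q(h,f).
$$

When a finite amount of gas spreads in the whole space, its density decays like $t^{-3}$ and the relative velocities at a given point decay like $t^{-1}$. The collision frequency is thus of order $\eps^{-1}t^{-3-\gamma}$. If $\eps$ is small, or if $\gamma\le-2$, collisions cannot be treated as a perturbation of free transport. These are the situations we are interested in.

\subsection{Main result}

We consider initial data of the form
\begin{equation}\label{eq:data}
F_{\rm in}(x,v)=F_0(x,v-ax),\qquad a\ge1,
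\end{equation}
that is, a profile $F_0$ to which the velocity field $ax$ has been added. For some $k$, $L$ and $C_0$, the profile satisfies
\begin{equation}\label{eq:class}
F_0\ge C_0^{-1}\la x\ra^{-k}\mathbf 1_{|v|\le1},\qquad
|\partial_x^\alpha\partial_v^\beta F_0|\le C_0\la x\ra^{-k-|\alpha|}\la v\ra^{-L}\quad\text{for }|\alpha|+|\beta|\le L .
\end{equation}
The solution is described in terms of
\begin{equation}\label{eq:XV}
X=\frac{x}{1+at},\qquad V=(1+at)v-ax,\qquad \theta=\frac1{\eps\la X\ra^{k}}\int_0^t(1+at')^{-3-\gamma}\dd t' .
\end{equation}
The last quantity measures the number of collisions per particle up to time $t$.

\begin{theo}\label{theo:main}
Let $Q$ be one of the operators above, $k>6$ and $\ell\ge20$. There is an integer $L$, and for every $C_0\ge1$ there are $A,C>0$, such that the following holds. If $F_0$ satisfies \eqref{eq:class} and
\begin{equation}\label{eq:regime}
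\max(a,\eps)\ge A,
\end{equation}
then \eqref{eq:main}, \eqref{eq:data} has a global classical solution, which is unique in the class of Section~\ref{sec:existence}, and
\begin{equation}\label{eq:bounds}
0\le F\le C\la X\ra^{-k}\la V\ra^{-\ell},\qquad |F-M[F]|\le C(1+\theta)^{-1/2}\la X\ra^{-k}\la V\ra^{-\ell}.
\end{equation}
Moreover:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \textup{(Global Euler limit.)} Let $a\ge A$. The compressible Euler system of a monatomic gas has a global classical solution whose initial data are the density, velocity and temperature of $F_{\rm in}$. If $M_E$ is the associated local Maxwellian, then
\begin{equation}\label{eq:euler}
\|F(t)-M_E(t)\|_{L^1_{x,v}}\le C\sqrt{\eps\,(a+t^{-1})}\qquad\text{for all }t>0\text{ and }\eps>0 .
\end{equation}
\item \textup{(Relaxation.)} Let $\gamma<-2$. There is a function $F_\infty(x,v)$, which for each $v$ is an isotropic Gaussian in $x$, such that $F(t,x+tv,v)\to F_\infty$ in $L^1_{x,v}$ and
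\begin{equation}\label{eq:relax}
\sup_{x,v}|F(t,x+tv,v)-F_\infty(x,v)|\le C_{a,\eps}\,(1+t)^{2+\gamma}.
\end{equation}
If $F_*(\cdot,v)$ is the isotropic Gaussian with the same moments against $(1,x,|x|^2)$ as $F_{\rm in}(\cdot,v)$, then $|F_\infty-F_*|\le C\max(a,\eps)^{-1/2}\la v/a\ra^{-k}\la v-ax\ra^{-\ell}$.
\end{enumerate}
\end{theo}

Multiplying the data by a constant amounts to changing $\eps$, so \eqref{eq:regime} contains two statements. If $a\ge A$, then \emph{every} positive multiple of $F_{\rm in}$ gives a global solution. The mass is arbitrary, and so is the distance of the velocity profile to the Maxwellians. If $a=1$, all small multiples give global solutions. This is a result near vacuum, and by (ii) the effect of collisions remains of order one as the amplitude tends to zero.

The lower bound in \eqref{eq:class} is a real restriction. It keeps the normalized velocity profiles in a compact set. It is met, with $a=1$, by any nonnegative Schwartz function after adding an arbitrarily small multiple of $\la x\ra^{-k}\mu(v-x)$, and $k$ may be as large as we wish. However, $A$ depends on $C_0$, and we do not prove that all small data are global when $\gamma<-2$.

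\medskip

Let us compare with earlier work. For general large data one only knows renormalized solutions \cite{DL,AV}. Near a constant Maxwellian, global classical solutions for long-range interactions were obtained by Guo \cite{Guo}, by Gressman and Strain \cite{GrS}, and by Alexandre, Morimoto, Ukai, Xu and Yang \cite{AMUXY}. Following Gualdani, Mischler and Mouhot \cite{GMM}, the Gaussian weights of these works were replaced by polynomial ones on the torus \cite{CM,HTT,AMSY,CHJ}, and then in the whole space by Carrapatoso and Gervais \cite{CG} and by Cao, Duan and Li \cite{CDL}. The estimates of \cite{CG} are our starting point.

For finite mass and cutoff kernels, small solutions go back to Illner and Shinbrot \cite{IS}; see also \cite{BGGL}. Luk \cite{Luk} proved the stability of vacuum for the Landau equation with $-2<\gamma<0$, and noted that dispersion seems too weak for his argument when $\gamma\le-2$. Chaturvedi \cite{Ch} treated the Boltzmann equation with $\gamma+2s>0$. Traveling Maxwellians were studied by He and Li \cite{HL} when collisions are weak, and at the linear level by Chaturvedi and Luk \cite{CL} for the Landau equation with very soft potentials. The closest result to (ii) is due to Li \cite{Li}, who showed that near-vacuum solutions of the Landau equation thermalize when $\gamma<-2$. That work leaves open whether finite regularity in $v$ suffices. Theorem~\ref{theo:main} shows that it does for the data \eqref{eq:data}--\eqref{eq:class}, and it also covers large mass and the Boltzmann equation.

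The compressible Euler limit was justified on bounded time intervals by Nishida \cite{Ni} and Caflisch \cite{Ca}, with initial layers in \cite{UA,La}, and for long-range interactions near local equilibrium in \cite{DYY,DuLi}. Limits valid for all large times are known around planar rarefaction waves, see for instance \cite{DYY2}. For the Euler system itself, global expanding solutions were found by Serre \cite{Se} and Grassin \cite{Gra}. Theorem~\ref{theo:main} is a kinetic counterpart of their results, uniform in the Knudsen number. We know of no earlier Euler limit which is global in time for three-dimensional data of finite mass far from local equilibrium.

\medskip

The proof starts from the projective change of variables \eqref{eq:XV}. It is classical \cite{BI,Se}, and related variables are used in \cite{HL,Li}. It maps $t\in[0,\infty)$ to a bounded interval, at the price of a collision frequency which blows up at the final time and vanishes at spatial infinity. We therefore need estimates that are uniform in this frequency.

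As in \cite{AEP}, we compare the solution with the spatially homogeneous flow, which is global thanks to \cite{GuS,ISV}. We also subtract the Maxwellian of the solution itself, as in \cite{LYY}. The linearized equation is then split into a part with polynomial decay and a part with Gaussian decay, following \cite{Ca,BMM,CG,DuLi}. As in \cite{Ca}, the derivatives of the Gaussian weight are moved to the polynomial part.

The main difficulty is that the polynomial part feeds the hydrodynamic modes, which are not dissipated, at the rate of the collision frequency. We control this transfer by means of a weight $\lambda(t,x)$. It is large enough to make the transfer integrable in time, and small enough for the transport errors to be absorbed by collisions. No Hilbert expansion is used, and the energy estimate loses no derivative.

Section~\ref{sec:collision} collects the spatially homogeneous estimates. In Section~\ref{sec:reduction} we change variables and define the weights. The linear and nonlinear estimates are proved in Sections~\ref{sec:linear} and~\ref{sec:nonlinear}, and Theorem~\ref{theo:main} in Section~\ref{sec:proof}.

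\subsection{Notations}

We write $\la v\ra=(1+|v|^2)^{1/2}$. The constants implied by $\lesssim$ and $\approx$ may depend on $Q$, $k$, $C_0$ and the exponents of the weights, but never on $a$ or $\eps$. A function $h(v)$ is called \emph{microscopic} if $\int\psi h\dd v=0$. For a Maxwellian $M$, we denote by $P_Mh$ the element of $\ker L_M=\operatorname{span}(\psi M)$ with the same moments as $h$. It is the orthogonal projection for the measure $M^{-1}\dd v$.

\section{Estimates on the collision operator}\label{sec:collision}

\subsection{Estimates in polynomially weighted spaces}

Let $\la f,h\ra_\ell=\int\la v\ra^{2\ell}fh\dd v$, with norm $\|\cdot\|_\ell$, and let $[h]_\ell=\|\la v\ra^\ell h\|_{H^s}$. For the Boltzmann operator, $\|h\|_{\ell,*}$ is the anisotropic norm of $H^{s,*}_v(\la v\ra^\ell)$ from \cite{CG}. For the Landau operator,
$$
\|h\|_{\ell,*}^2=\|h\|_{\ell-3/2}^2+\int\la v\ra^{2\ell}A[\mu]\nabla h\cdot\nabla h\dd v .
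$$
In both cases (see \cite[Lemma 2.7]{CG} for the first)
\begin{equation}\label{eq:iso}
[h]_{\ell+\gamma/2}\lesssim\|h\|_{\ell,*}\lesssim[h]_{\ell+2}.
\end{equation}

\begin{prop}\label{prop:Q}
Let $\ell\ge20$. For smooth enough $f,g,h$,
\begin{align}
|\la Q(f,g),h\ra_\ell|&\lesssim\|f\|_{13}[g]_{\ell+4}\|h\|_{\ell,*}+\big([f]_{15}\|g\|_{\ell,*}+\|f\|_{\ell+\gamma/2}[g]_{15}\big)\|h\|_{\ell+\gamma/2},\label{eq:Q1}\\
\la Q(f,h),h\ra_\ell&\lesssim\|f\|_{13}\|h\|_{\ell,*}^2+\big([f]_{15}\|h\|_{\ell,*}+\|f\|_{\ell+\gamma/2}[h]_{15}\big)\|h\|_{\ell+\gamma/2}.\label{eq:Q2}
\end{align}
If $f\ge0$, then, with $c,C>0$ depending on a lower bound for $\int f$ and an upper bound for $[f]_{\ell+4}$,
\begin{equation}\label{eq:garding}
\max\big(\la Q(f,h),h\ra_\ell,\ \la L_fh,h\ra_\ell\big)\le-c\|h\|_{\ell,*}^2+C\|h\|^2_{\ell+\gamma/2}.
\end{equation}
If $\cA$ is the multiplication by $A_0\mathbf 1_{|v|\le A_0}$ and $A_0$ is large enough, then
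\begin{equation}\label{eq:diss}
\la(L_\mu-\cA)h,h\ra_\ell\le-c\|h\|^2_{\ell,*}.
\end{equation}
Finally,
\begin{equation}\label{eq:gauss}
\int(L_\mu h)h\mu^{-1}\dd v\le-c\,\big\|\la v\ra^{\gamma/2}\mu^{-1/2}(h-P_\mu h)\big\|_{H^s}^2 .
\end{equation}
\end{prop}

\begin{proof}
Estimate \eqref{eq:gauss} is the usual coercivity of the linearized operator \cite{AMUXY,GrS,Guo}. In \eqref{eq:garding} it is enough to treat $Q(f,h)$, because \eqref{eq:Q1} gives $|\la Q(h,f),h\ra_\ell|\lesssim\|h\|_{\ell,*}\|h\|_{\ell+\gamma/2}$.

\step{1}{The Boltzmann operator}
Estimates \eqref{eq:Q1} and \eqref{eq:Q2} are \cite[Proposition 2.8]{CG}, combined with \eqref{eq:iso}. Estimate \eqref{eq:diss} follows from \cite[Proposition 3.1]{CG}, which states that $\la L_\mu h,h\ra_\ell\le-c\|h\|_{\ell,*}^2+C\|h\|_0^2$.

For \eqref{eq:garding}, let $H=\la v\ra^\ell h$. The commutator estimate \cite[Lemma 2.10]{CG}, the cancellation lemma and \cite[Lemma 2.1]{CG} give
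$$
\la Q(f,h),h\ra_\ell\le-\frac12\int|v-v_*|^\gamma b\,f(v_*)\big(H(v')-H(v)\big)^2\dd\sigma\dd v_*\dd v+C\|h\|_{\ell,*}\|h\|_{\ell+\gamma/2}.
$$
Since $|v-v_*|^\gamma\gtrsim\la v\ra^\gamma\la v_*\ra^\gamma$, the integral is at least $c\|h\|_{\ell,*}^2-C\|h\|_{\ell+\gamma/2}^2$, by \cite[Lemma 2.7]{CG} applied with the function $\la v\ra^\gamma f$.

\step{2}{The Landau operator}
Let $|\xi|_\mu^2=A[\mu]\xi\cdot\xi\approx\la v\ra^{-3}(|\xi|^2+|v\times\xi|^2)$. We use the standard bounds
$$
|A[f]\xi\cdot\xi'|\lesssim\|f\|_{13}|\xi|_\mu|\xi'|_\mu,\qquad\big\|\la v\ra^2\Div A[f]\big\|_{L^\infty+L^6}\lesssim\|f\|_{13},
$$
and $A[f]\gtrsim A[\mu]$ for $f$ as in \eqref{eq:garding}. With $\varrho=\la v\ra^{2\ell}$ we have $|\nabla\varrho|_\mu\lesssim\la v\ra^{-5/2}\varrho$. One integration by parts and the Sobolev embedding bound $|\la Q(f,g),h\ra_\ell|$ by the first term in \eqref{eq:Q1}. Since $\Div\Div A[f]=-8\pi f$, we also have
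$$
\la Q(f,h),h\ra_\ell=-\int\varrho A[f]\nabla h\cdot\nabla h-\int hA[f]\nabla h\cdot\nabla\varrho+\int h^2\Big(\frac12\Div A[f]\cdot\nabla\varrho+4\pi f\varrho\Big).
$$
The last integral is bounded by $C\|f\|_{13}\|\la v\ra^{\ell-3/2}h\|_{L^2\cap L^4}^2$, which gives \eqref{eq:Q2} and \eqref{eq:garding}. When $f=\mu$, the bracket is equivalent to $-2\ell|v|^{-3}\varrho$ at infinity, and the second integral is of lower order. Together with $|\la Q(h,\mu),h\ra_\ell|\lesssim\|h\|_{13}\|h\|_{\ell,*}$, this gives \eqref{eq:diss}.
\end{proof}

We shall mostly use two simpler consequences of \eqref{eq:Q1} and \eqref{eq:Q2}:
\begin{align}
|\la Q(f,g),h\ra_\ell|&\lesssim\big([f]_{15}[g]_{\ell+4}+[f]_{\ell+4}[g]_{15}\big)\|h\|_{\ell,*},\label{eq:tame}\\
\la L_fh,h\ra_\ell&\lesssim[f]_{15}\|h\|_{\ell,*}^2+[f]_{\ell+4}[h]_{15}\|h\|_{\ell,*}.\label{eq:pert}
\end{align}
The operator $Q$ commutes with translations and is homogeneous under dilations. Hence all these estimates remain true when $\mu$ is replaced by a Maxwellian of velocity $u$ and temperature $\vartheta$, and $\la v\ra$ by $(\vartheta+|v-u|^2)^{1/2}$, the norm $\|\cdot\|_{\ell,*}$ being translated and dilated accordingly. The constants are uniform over compact sets of Maxwellians.

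\subsection{The spatially homogeneous flow}

Let $\Phi_\theta g$ be the solution at time $\theta$ of $\partial_\theta\varphi=Q(\varphi,\varphi)$, $\varphi(0)=g$. We need its relaxation together with that of its derivatives with respect to parameters.

\begin{prop}\label{prop:hom}
For all $n$ and $\ell$ there is $L$ with the following property. Let $g(y,v)$, with $y$ in an open subset of $\R^4$, satisfy
\begin{equation}\label{eq:homclass}
g\ge C_0^{-1}\mathbf 1_{|v|\le1},\qquad|\partial^\alpha_{y,v}g|\le C_0\la v\ra^{-L}\quad\text{for }|\alpha|\le L .
\end{equation}
Then $\|\partial_{y,v}^\alpha(\Phi_\theta g-M[g])\|_\ell\lesssim(1+\theta)^{-3}$ for $|\alpha|\le n$ and $\theta\ge0$.
\end{prop}

\begin{proof}
We may assume $\ell\ge26$. Put $\ell'=\ell+6(n+4)$, $M=M[g]$ and $r=\Phi_\theta g-M$. We use the following known facts, valid for $L$ large.
\begin{enumerate}[label=(\alph*),leftmargin=*]
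\item The solution is global and its Fisher information is nonincreasing, so it is bounded in $L^3$ \cite{GuS,ISV}. On each bounded time interval, $[\Phi_\theta g]_{\ell'+4}$ is bounded in terms of $C_0$. This follows from the $L^3$ bound and the local existence, continuation and regularity theory of \cite{HST1,HST2,HST3} for the Boltzmann equation (see \cite[Theorem 2.1]{ISV}), and of \cite{HJL} for the Landau equation.
\item For the Boltzmann equation, the time average over $[0,\theta]$ of $\|r\|_{L^1}$ tends to zero. If $g$ has a moment of order $j>2$, the time average of the moment of order $j+\gamma$ stays bounded \cite[Theorem 1]{CCL}. For the Landau equation, $\|r\|_{L^1}$ decays like a negative power of $\theta$ and the moments grow at most linearly \cite{CDH}.
\end{enumerate}

\step{1}{Bounded times}
By (a), (b) and interpolation, $\liminf_{\theta\to\infty}\|r\|_{\ell'}=0$ for each $g$. The functions of $v$ satisfying \eqref{eq:homclass} form a compact set for $\|\cdot\|_{\ell'}$. The map $\Phi_\theta$ is continuous on this set, as one sees by applying \eqref{eq:Q1} and \eqref{eq:garding} to the difference of two solutions. So for each $\delta>0$ there is $\theta_1$ such that every trajectory satisfies $\|r(\theta_g)\|_{\ell'}\le\delta$ at some time $\theta_g\le\theta_1$.

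On a given time interval, set
$$
\Nt h\Nt_j^2=\sup_\theta\|h\|_j^2+\int\|h\|_{j,*}^2\dd\theta,\qquad\Nt S\Nt_j'=\sup_{\Nt h\Nt_j\le1}\int|\la S,h\ra_j|\dd\theta .
$$
By \eqref{eq:iso}--\eqref{eq:Q2}, for $j\ge20$,
\begin{equation}\label{eq:trilin}
\Nt Q(f,h)\Nt'_j\lesssim\Nt f\Nt_j\Nt h\Nt_{j+6},\qquad\int\la Q(f,h),h\ra_j\dd\theta\lesssim\Nt f\Nt_j\Nt h\Nt_j^2 .
\end{equation}
A derivative $\partial^\alpha\Phi_\theta g$ solves the equation linearized around $\Phi_\theta g$, with a source which is bilinear in derivatives of lower order. By \eqref{eq:garding}, \eqref{eq:trilin} and induction, it is bounded on $[0,\theta_1]$ for the norm $\Nt\cdot\Nt_{\ell'-6|\alpha|}$. The same estimates for difference quotients justify the differentiation in $y$.

\step{2}{A linear estimate}
We now work on $[\theta_g,\infty)$, with the norms adapted to $M$. Let $h$ be a microscopic solution of $\partial_\theta h=L_Mh+Q(r,h)+S$. We claim that, if $j\ge26$ and $\Nt r\Nt_j$ is small,
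\begin{equation}\label{eq:homlin}
\Nt h\Nt_j\lesssim\|h(\theta_g)\|_j+\Nt S\Nt_j'+\Nt S\Nt_{20}'.
\end{equation}
Since $P_Mh=0$, we have $h=h_1+h_2$, where $h_2(\theta_g)=0$ and
$$
\partial_\theta h_1=(L_M-\cA)h_1+Q(r,h)+S,\qquad\partial_\theta h_2=(L_M-P_M)h_2+(\cA-P_M)h_1 .
$$
Apply \eqref{eq:diss} to $h_1$ with the exponent $20$, and then \eqref{eq:gauss} to $h_2$. This gives
$$
\Big(\int\|h\|_0^2\dd\theta\Big)^{1/2}\lesssim\Nt h_1\Nt_{20}\lesssim\|h(\theta_g)\|_{20}+\Nt r\Nt_j\Nt h\Nt_j+\Nt S\Nt'_{20}.
$$
On the other hand, \eqref{eq:diss} and \eqref{eq:trilin} applied directly to $h$ give
$$
\Nt h\Nt_j^2\lesssim\|h(\theta_g)\|_j^2+\int\|h\|_0^2\dd\theta+\Nt r\Nt_j\Nt h\Nt_j^2+\Nt S\Nt'_j\Nt h\Nt_j .
$$
These two inequalities imply \eqref{eq:homlin}.

\step{3}{Conclusion}
Taking $h=r$ and $S=0$, a continuity argument gives $\Nt r\Nt_{\ell'}\lesssim\delta$ if $\delta$ is small. Next take $h=(1+\theta)^i\partial^\alpha r$, with $i\le3$ and $j=\ell'-6(i+|\alpha|)$. This function is microscopic. Its source contains $Q(h,r)$ if $\alpha\ne0$, which is absorbed by \eqref{eq:trilin}. The other terms are $i(1+\theta)^{i-1}\partial^\alpha r$ and
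$$
(1+\theta)^iL_{\partial^\beta M}\partial^{\alpha-\beta}r\quad(0<\beta\le\alpha),\qquad(1+\theta)^iQ(\partial^\beta r,\partial^{\alpha-\beta}r)\quad(0<\beta<\alpha).
$$
They are bounded by \eqref{eq:tame}, \eqref{eq:trilin} and induction on $i+|\alpha|$.
\end{proof}

\section{Reduction to a bounded time interval}\label{sec:reduction}

\subsection{Change of variables}

Let $\tau=t/(1+at)$ and $F(t,x,v)=G(\tau,X,V)$. The map $(x,v)\mapsto(X,V)$ has Jacobian $1$, and it preserves local Maxwellians and collision invariants. Moreover,
$$
(\partial_t+v\cdot\nabla_x)F=(1+at)^{-2}(\partial_\tau+V\cdot\nabla_X)G,\qquad Q(F,F)=(1+at)^{-3-\gamma}Q(G,G).
$$
Until Section~\ref{sec:back} we write $(t,x,v)$ instead of $(\tau,X,V)$. With $\cT=\partial_t+v\cdot\nabla_x$ and $T=1/a\le1$, the problem becomes
\begin{equation}\label{eq:G}
\cT G=\kappa(t)Q(G,G)\quad\text{on }[0,T),\qquad G(0)=F_0,\qquad\kappa(t)=\eps^{-1}(1-t/T)^{1+\gamma}.
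\end{equation}
We set
$$
m=\la x\ra^{-k},\qquad\Theta(t)=\int_0^t\kappa\dd t',\qquad\nu=m\kappa,\qquad\theta=m\Theta .
$$
Thus $\nu$ is the local collision frequency and $\theta$ is the quantity in \eqref{eq:XV}. Since $\gamma\ge-3$, we have $\Theta\le(\eps a)^{-1}(1-t/T)^{-1}$. Therefore
\begin{equation}\label{eq:eta}
\eta:=\int_0^T\min(1,\Theta)^2\dd t\le\frac2{\max(a,\eps)} .
\end{equation}
This is the only small parameter of the proof.

For $\alpha=(\alpha',\alpha'')\in\mathbf N^3\times\mathbf N^3$, let
$$
Z^\alpha=\partial_x^{\alpha'}(\partial_v+t\partial_x)^{\alpha''},\qquad h^{(\alpha)}=m^{-1}\la x\ra^{|\alpha'|}Z^\alpha h,\qquad\mathrm d\bar x=\la x\ra^{-3}\dd x .
$$
The operators $Z^\alpha$ commute with $\cT$, obey the Leibniz rule for $Q$, and preserve microscopic functions. Note that
\begin{equation}\label{eq:norma}
|h^{(\alpha)}|^2\dx=\la x\ra^{p_\alpha}|Z^\alpha h|^2\dd x,\qquad p_\alpha=2k+2|\alpha'|-3 .
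\end{equation}

\subsection{The approximate solution}

Let $G_{\rm fr}(t,x,v)=F_0(x-tv,v)$ be the free solution. At each point $(t,x)$ define
$$
\bar G=\Phi_{\Theta(t)}G_{\rm fr},\qquad\bar M=M[\bar G]=M[G_{\rm fr}],\qquad J=\bar G-\bar M,\qquad E=\cT\bar G-\kappa Q(\bar G,\bar G).
$$
By \eqref{eq:class}, $\bar M/m$ stays in a compact set of Maxwellians, and its parameters have bounded derivatives in $(t,x)$.

\begin{lem}\label{lem:app}
For any $j$, if $L$ is large enough, then for $|\alpha|\le10$
$$
[\bar G^{(\alpha)}]_j\lesssim1,\qquad[J^{(\alpha)}]_j\lesssim(1+\theta)^{-3},\qquad\|E^{(\alpha)}\|_j\lesssim\la x\ra^{-1}\min(1,\theta).
$$
In particular $\int_0^T\!\int\|E^{(\alpha)}\|_j^2\dx\dd t\lesssim\eta$.
\end{lem}

\begin{proof}
Fix $(t,x)$. For $y=(y_0,y')$ near $0$, let
$$
g(y,v)=m(x)^{-1}G_{\rm fr}\big(t+\la x\ra y_0,\,x+\la x\ra y',\,v\big).
$$
Since $\la x\ra\lesssim\la x-tv\ra\la v\ra$, this family satisfies \eqref{eq:homclass} uniformly in $(t,x)$, with an exponent that tends to infinity with $L$. As $Q$ is quadratic, $\Phi_\Theta(mg)=m\Phi_\theta g$. The first two bounds then follow from Proposition~\ref{prop:hom}. Moreover,
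$$
E(t,x+\la x\ra y',v)=m(x)\la x\ra^{-1}(\partial_{y_0}+v\cdot\nabla_{y'})\Phi_\theta g\big|_{y_0=0}.
$$
The function $(\partial_{y_0}+v\cdot\nabla_{y'})\Phi_\theta g$ vanishes at $\theta=0$. It is bounded together with its derivatives, and so is its derivative in $\theta$, by the equation, the Leibniz rule and \eqref{eq:tame}. This gives the third bound.
\end{proof}

Given a solution $G$ of \eqref{eq:G}, we put $M=M[G]$ and write
\begin{equation}\label{eq:decomp}
f=G-\bar G=\tM+R,\qquad\tM=M-\bar M,\qquad\text{so that}\quad G=M+J+R .
\end{equation}
Both $J$ and $R$ are microscopic, and $f(0)=0$.

\subsection{Weights and energy}

Let $\theta_*=T\nu(0,x)$ and define $\lambda(t,x)$ by
$$
\frac1\lambda=\frac1{(1+\theta)^2}+\frac{1+\theta_*}{(1+\theta_*+\theta)^2}.
$$

\begin{lem}\label{lem:lambda}
One has
\begin{gather}
\tfrac12(1+\theta)\le\lambda\le(1+\theta)^2,\qquad|\partial_t\lambda|\le\frac{2\nu\lambda}{1+\theta},\qquad|\nabla_x\lambda|\lesssim\frac{\lambda}{\la x\ra},\label{eq:lambda1}\\
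\int_0^T\frac\nu\lambda\dd t\le2,\qquad\lambda\lesssim1+\nu .\label{eq:lambda2}
\end{gather}
\end{lem}

\begin{proof}
Since $\partial_t\theta=\nu$, only the last inequality needs an argument. With $\sigma=1-t/T$ we have $\theta=\theta_*\int_\sigma^1r^{1+\gamma}\dd r$ and $\nu\ge\theta_*\sigma^{1+\gamma}$. For $-3\le\gamma\le-1$ the integral is $\lesssim\sigma^{(1+\gamma)/2}$. Hence $\theta_*\le\nu$ and $\theta^2\lesssim\theta_*\nu$, and so $\lambda\lesssim1+\theta_*+\theta^2/(1+\theta_*)\lesssim1+\nu$.
\end{proof}

Let $\bar u,\bar\vartheta$ be the velocity and temperature of $\bar M$, and let $\omega=(\bar\vartheta+|v-\bar u|^2)^{1/2}$. Then $\omega\approx\la v\ra$ and $|\cT\omega|\lesssim\omega$. From now on the norms of Section~\ref{sec:collision} are built on $\omega$ instead of $\la v\ra$.

For a finite sum $w=\sum c_i(t,x)\omega^{2j_i}$ with $c_i\ge0$, let $\la\cdot,\cdot\ra_w$ and $|\cdot|_w$ be the inner product and the norm of $L^2(w\dd v)$. We also set
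$$
|h|_{w,*}^2=\sum c_i\|h\|_{j_i,*}^2,\qquad[h]_w^2=\sum c_i[h]_{j_i}^2,\qquad|S|_{w,-*}=\sup_{|h|_{w,*}\le1}|\la S,h\ra_w| .
$$
For the sums used below, $[h]_w\approx\|w^{1/2}h\|_{H^s}$, and $w\lesssim w'$ implies $[h]_w\lesssim[h]_{w'}$. Summing \eqref{eq:tame} gives
\begin{equation}\label{eq:tamew}
|Q(f,g)|_{w,-*}\lesssim[f]_{15}[g]_{\omega^8w}+[f]_{\omega^8w}[g]_{15}.
\end{equation}

Our weights are
$$
w_{j,p}=\varpi\big(\omega^{10}+q\,(\lambda+\omega^9)\big),\qquad w^0_{j,p}=\varpi\,\omega^{10},
$$
where
$$
\varpi=\omega^{2j}\Big(1+\frac{\omega^p}{\la x\ra^p}\Big),\qquad q=\exp\Big(\frac{A_1}{1+\theta}\Big).
$$
The constant $A_1$ is fixed in Proposition~\ref{prop:linear}. The factor $q$ is bounded and decreases in time; it is a ghost weight in the sense of Alinhac \cite{Al}. Neither $q$ nor $\lambda$ multiplies the highest power of $\omega$, and this is what allows us to control their spatial derivatives. For $|\alpha|\le8$ put
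$$
w_\alpha=w_{\ell+14(8-|\alpha|),\,p_\alpha},\qquad\underline w_\alpha=w_{\ell,\,p_\alpha},
$$
and define $w^0_\alpha$, $\underline w^0_\alpha$ in the same way. We fix $\bar\ell$ such that all these weights are $\lesssim q\lambda\omega^{2\bar\ell-8}$, and we take $L$ such that Lemma~\ref{lem:app} holds with $j=\bar\ell$. Since $|p_\alpha-p_\beta|\le16$, we have $\omega^{12}w_\alpha\lesssim w_\beta$ when $|\beta|<|\alpha|$. By \eqref{eq:iso},
\begin{equation}\label{eq:hier}
[h]_{\omega^8w_\alpha}\lesssim|h|_{w_\beta,*}\qquad\text{if }|\beta|<|\alpha| .
\end{equation}

The energy and the dissipation are
\begin{align*}
\cE(t)&=\sup_{[0,t]}\Big(\sum_{|\alpha|\le8}\int|f^{(\alpha)}|^2_{w^0_\alpha}\dx+\sum_{|\alpha|\le7}\int|R^{(\alpha)}|^2_{w_\alpha}\dx\Big),\\
\cD_n(t)&=\sum_{|\alpha|=n}\int_0^t\!\!\int\nu|R^{(\alpha)}|^2_{w_\alpha,*}\dx\dd t',\qquad\cD=\cD_0+\dots+\cD_7 .
\end{align*}
The functions $\la x\ra,\nu,\lambda,q$ are comparable to constants on each dyadic shell in $x$. We apply the embedding $H^2\subset L^\infty$ on the rescaled shells, and use $\partial_v=(\partial_v+t\partial_x)-t\partial_x$. This gives
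\begin{align}
\sup_x[R^{(\beta)}]_{15}^2&\lesssim\cE&&\text{if }|\beta|\le4,\label{eq:sob1}\\
\sup_x[R^{(\beta)}]^2_{\omega^8w_\alpha}\lesssim\cE,\qquad\int_0^t\sup_x\nu[R^{(\beta)}]^2_{\omega^8w_\alpha}\dd t'&\lesssim\cD&&\text{if }|\beta|+3<|\alpha| .\label{eq:sob2}
\end{align}
In particular, \eqref{eq:sob2} holds for $\beta=0$ with any of the weights $\underline w_\alpha$.

In the next two sections $G$ is a solution on an interval $[0,t]$, $t<T$, such that
\begin{equation}\label{eq:boot}
\cE(t)+\cD(t)\le\delta,
\end{equation}
where $\delta$ is small and independent of $a$ and $\eps$. Then $M/m$ stays in a compact set of Maxwellians. Its parameters have bounded derivatives in $x$, and also in $t$ by the conservation laws, which do not involve $\kappa$.

\section{Linear theory}\label{sec:linear}

In this section $c$ and $C$ do not depend on $A_1$, whereas $C'$ and the constants in $\lesssim$ may.

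\subsection{Estimates in polynomially weighted spaces}

\begin{lem}\label{lem:poly}
Let $w=w_{j,p}$ be one of the weights $w_\alpha$, $\underline w_\alpha$. If $A_0$ is large and $\delta$ is small, then at each point $(t,x)$
\begin{multline*}
\la x\ra^{-p}\int\cT\big(\la x\ra^pw\big)h^2\dd v+2\big\la(\kappa L_{G-R}-\nu\cA)h,h\big\ra_w\\
\le-c\nu|h|_{w,*}^2-(A_1-C)\frac{q\nu}{(1+\theta)^2}|h|^2_{\varpi(\lambda+\omega^9)}+C'|h|_w^2 .
\end{multline*}
Moreover, for any $S'$,
\begin{equation}\label{eq:pair}
|\la S',h\ra_w|\lesssim\|S'\|_{\bar\ell}\big(|h|_w+\nu^{1/2}|h|_{w,*}\big).
\end{equation}
\end{lem}

\begin{proof}
\step{1}{The collision term}
We have $G-R=\bar G+\tM=\bar M+J+\tM$. For large $\theta$ we use \eqref{eq:diss} for the Maxwellian $\bar M/m$, and treat $(J+\tM)/m$ as a small perturbation by \eqref{eq:pert}. For bounded $\theta$ we use \eqref{eq:garding} for $\bar G/m$, and \eqref{eq:pert} for $\tM/m$. For each power $\omega^{2i}$ occurring in $w$, we obtain
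$$
\la(L_{(G-R)/m}-\cA)h,h\ra_i\le-c\|h\|_{i,*}^2+C(1+\theta)^{-2}\|h\|^2_{i+\gamma/2}.
$$
We multiply by $\nu$ and sum. Since $\gamma\le-1$, we have $\omega^\gamma w\le Cq\varpi(\lambda+\omega^9)$, so the error has the required form.

\step{2}{The transport term}
Young's inequality gives $|\cT(\la x\ra^p+\omega^p)|\le C(\la x\ra^p+\omega^p)$, hence $|\cT(\la x\ra^p\varpi)|\le C\la x\ra^p\varpi$. The identity $\partial_tq=-A_1q\nu(1+\theta)^{-2}$ produces the term with $A_1$.

Let $\sigma>0$ be small. Distinguishing whether $\omega^{|\gamma|}\le\sigma(1+\theta)$ or not, we get from \eqref{eq:lambda1}
$$
|\partial_t\lambda|\le2\sigma\nu\lambda\omega^\gamma+C_\sigma\nu(1+\theta)^{-2}\omega^9 .
$$
The first term is absorbed by $\nu|h|^2_{w,*}$, with $\sigma$ independent of $A_1$. The second has the required form.

Finally, the spatial derivatives of $q$ and $\lambda$ contribute at most $C'\varpi(\lambda\omega+\omega^{10})$. By \eqref{eq:lambda2} and $10+\gamma\ge7$, for any $\sigma'>0$,
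$$
\lambda\omega\le C_{\sigma'}\lambda+\sigma'\lambda\omega^7\le C_{\sigma'}\lambda+C\sigma'\big(\omega^{10}+\nu\omega^{10+\gamma}\big).
$$
For $\sigma'$ small the last term is absorbed by $\nu|h|_{w,*}^2$, and the others give $C'|h|_w^2$.

\step{3}{Proof of \eqref{eq:pair}}
The left-hand side is $\lesssim\lambda^{1/2}\|S'\|_{\bar\ell}\,|h|_{\omega^\gamma w}$, and $\lambda^{1/2}\lesssim1+\nu^{1/2}$.
\end{proof}

\subsection{Estimates on the full linearized operator}

The next proposition is the main step of the proof. For a weight $w=w_{j,p}$, we measure a pair of sources by
$$
\cS_w(S,S')=\int_0^t\!\!\int\la x\ra^p\big(\nu\,|S/m|^2_{w,-*}+\|S'\|_{\bar\ell}^2\big)\dd x\dd t' .
$$

\begin{prop}\label{prop:linear}
Let $A_1$ be large, and then $\delta$ small. Let $w=\underline w_\alpha$ and $p=p_\alpha$, and let $H$ solve
\begin{equation}\label{eq:H}
\cT H=\kappa L_GH+\kappa S+S',\qquad H(0)=0 .
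\end{equation}
Then
\begin{equation}\label{eq:lin1}
\sup_{[0,t]}\int\la x\ra^p|H|^2_{w^0}\dd x\lesssim\cS_w(S,S').
\end{equation}
If $H$ is microscopic, then also
\begin{equation}\label{eq:lin2}
\int_0^t\!\!\int\la x\ra^p\nu\lambda\|H\|_0^2\dd x\dd t'\lesssim\cS_w(S,S').
\end{equation}
\end{prop}

\begin{proof}
Put $\iota=1$ if $H$ is microscopic and $\iota=0$ otherwise, and write $P=P_M$. Let
$$
\|h\|_M=\|(m/M)^{1/2}h\|_{L^2},\qquad\|h\|_{M,*}=\|\la v\ra^{\gamma/2}(m/M)^{1/2}h\|_{H^s}.
$$
These norms control $\|h\|_j$ and $[h]_j$ respectively, for every $j$.

\step{1}{The splitting}
With constants $c_1,C_1>0$ to be chosen, define
$$
K=c_1+\frac{C_1q}{(1+\theta)^2},\qquad\Psi=\int_0^t\frac\nu\lambda\dd t',\qquad W=\la x\ra^p\lambda^\iota Ke^{-\Psi}\frac mM ,
$$
and $\zeta=\frac12\big(\cT\log W-\partial_t\log(Ke^{-\Psi})\big)$. By Lemma~\ref{lem:lambda}, $0\le\Psi\le2$ and $|\nabla_x\Psi|\le C$. Therefore
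$$
\zeta=\frac\iota2\frac{\partial_t\lambda}\lambda+\zeta',\qquad|\zeta'|\le C'\la v\ra^3,
$$
where $C'$ may now depend on $c_1$ and $C_1$ as well. Consider the linear system, with zero initial data,
\begin{align*}
\cT H_1&=(\kappa L_G-\nu\cA)H_1+\kappa L_{J+R}H_2+\zeta H_2+\kappa S+S',\\
\cT H_2&=(\kappa L_M-\iota\nu P)H_2-\zeta H_2+\nu(\cA-\iota P)H_1 .
\end{align*}
Since $\kappa$ is bounded on $[0,t]$, the energy estimate below provides a solution in the usual way. By \eqref{eq:decomp}, both $H_1+H_2$ and $H$ solve \eqref{eq:H} with $\kappa L_G$ replaced by $\kappa L_G-\iota\nu P$. That equation has at most one solution, by Lemma~\ref{lem:poly}, \eqref{eq:pert} and Gr\"onwall's lemma. Hence $H=H_1+H_2$.

\step{2}{The Gaussian part}
Set
$$
d=\nu\big(\lambda^\iota\|H_2-PH_2\|^2_{M,*}+\lambda^{2\iota-1}\|PH_2\|_M^2\big).
$$
Since $\lambda\ge1/2$, for both values of $\iota$ we have
\begin{equation}\label{eq:d}
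\nu\lambda^{2\iota-1}\|H_2\|_{M,*}^2\le Cd .
\end{equation}
When we differentiate $\iint WH_2^2$, the term $-\zeta H_2$ cancels all of $\cT\log W$ except $\partial_t\log(Ke^{-\Psi})$, which is at most $-\nu/\lambda$. This term controls $PH_2$ when $\iota=0$, and the term $-\nu P$ does so when $\iota=1$. The coupling satisfies
$$
\Big|\int(\cA-\iota P)H_1\;H_2\,\frac mM\dd v\Big|\le C\|H_1\|_{15}\|H_2\|_{M,*}.
$$
Using \eqref{eq:gauss}, \eqref{eq:d} and Young's inequality, we obtain
\begin{equation}\label{eq:H2}
\frac{\mathrm d}{\mathrm dt}\iint WH_2^2\dd v\dd x+c\int\la x\ra^pKd\dd x\le C\int\la x\ra^pK\nu\lambda\|H_1\|_{15}^2\dd x .
\end{equation}

\step{3}{The polynomial part}
We apply Lemma~\ref{lem:poly} to $H_1$. The term $\kappa L_RH_1$ is absorbed, by \eqref{eq:pert} and \eqref{eq:sob2}. By \eqref{eq:tamew}, Lemma~\ref{lem:app}, \eqref{eq:lambda1} and \eqref{eq:d},
\begin{align*}
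\nu|L_{J/m}H_2|^2_{w,-*}+\iota\nu\Big|\frac{\partial_t\lambda}{\nu\lambda}H_2\Big|_{w,-*}^2&\le Cq\nu\lambda\Big(\frac1{(1+\theta)^6}+\frac\iota{(1+\theta)^2}\Big)\|H_2\|^2_{M,*}\le\frac{Cq}{(1+\theta)^2}\,d .
\end{align*}
Next, we separate $PH_2$ from $H_2-PH_2$ and use \eqref{eq:sob2}. This gives
$$
\nu|L_{R/m}H_2|_{w,-*}^2\lesssim\nu[R^{(0)}]^2_{\omega^8w}\|H_2\|_{M,*}^2\lesssim\delta d+\chi(t)\|H_2\|_M^2,
$$
where $\chi(t)=\sup_x\nu[R^{(0)}]_{\omega^8w}^2$ satisfies $\int_0^t\chi\lesssim\delta$. The terms $\zeta'H_2$ and $S'$ are estimated by \eqref{eq:pair}. Altogether,
\begin{multline}\label{eq:H1}
\frac{\mathrm d}{\mathrm dt}\int\la x\ra^p|H_1|_w^2\dd x+\int\la x\ra^p\Big(c\nu|H_1|^2_{w,*}+c(A_1-C)\frac{q\nu\lambda}{(1+\theta)^2}\|H_1\|_{15}^2\Big)\dd x\\
\le\int\la x\ra^p\Big(\frac{Cq}{(1+\theta)^2}+C'\delta\Big)d\dd x+C'(1+\chi)\int\la x\ra^p\big(|H_1|_w^2+\|H_2\|_M^2\big)\dd x+C'\frac{\mathrm d\cS_w}{\mathrm dt}.
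\end{multline}

\step{4}{Choice of the constants}
We add \eqref{eq:H2} and \eqref{eq:H1}, and choose the constants in the following order.
\begin{itemize}[leftmargin=*]
\item Since $\lambda\|H_1\|^2_{15}\le C|H_1|_{w,*}^2$, a small $c_1$ makes the part $c_1$ of $K$ harmless on the right of \eqref{eq:H2}.
\item A large $C_1$ lets $cKd$ absorb $Cq(1+\theta)^{-2}d$.
\item A large $A_1$ lets the left of \eqref{eq:H1} absorb the rest of the right of \eqref{eq:H2}.
\item A small $\delta$ lets $cc_1d$ absorb $C'\delta d$.
\end{itemize}
Since $T\le1$, Gr\"onwall's lemma gives
$$
\sup_{[0,t]}\int\la x\ra^p\big(|H_1|_w^2+\|H_2\|_M^2\big)\dd x+\int_0^t\!\!\int\la x\ra^p\big(\nu|H_1|^2_{w,*}+d\big)\dd x\dd t'\lesssim\cS_w(S,S').
$$
This implies \eqref{eq:lin1} and, by \eqref{eq:d} with $\iota=1$, also \eqref{eq:lin2}.
\end{proof}

The constants $A_0$ and $A_1$ are fixed from now on.

\section{Nonlinear estimates}\label{sec:nonlinear}

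Throughout this section we write
$$
\cK(t)=\eta+\int_0^t\cE(t')\dd t' .
$$
Since $Q(M,M)=Q(\bar M,\bar M)=0$, the equation for $f$ is
\begin{equation}\label{eq:f}
\cT f=\kappa\big(L_{G-R}R+Q(R,R)+L_J\tM\big)-E .
\end{equation}
Every term multiplied by $\kappa$ contains $R$ or $J$. This is the reason for using the Maxwellian of $G$ itself in \eqref{eq:decomp}.

\subsection{The macroscopic part}

Let $U=\int\psi G\dd v$ and $\tU=\int\psi f\dd v$, and put $u_n=\sum_{|\beta|\le n}|\tU^{(\beta)}|$. Then $\int u_8^2\dx+\sup_xu_6^2\lesssim\cE$. By \eqref{eq:f},
$$
\partial_t\tU=-\Div_x\int v\,\psi f\dd v-\int\psi E\dd v .
$$
Thus $u'=\sum_{|\beta|\le7}|(\partial_t\tU)^{(\beta)}|$ satisfies $\int_0^t\!\int u'^2\dx\dd t'\lesssim\cK$. Since $\tU(0)=0$, integrating in time at fixed $x$ gives
\begin{equation}\label{eq:macro}
\int\sup_{[0,t]}u_7^2\dx\lesssim\cK .
\end{equation}

We regard the Maxwellian as a function $\mathsf M(U)$ of its moments. It is smooth and homogeneous of degree one, and the range of $\mathsf M'(U)$ is $\ker L_M$. For $|\alpha|=8$, put
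$$
N_\alpha=Z^\alpha\tM-\mathsf M'(U)Z^\alpha\tU .
$$
This expression contains at most seven derivatives of $\tU$, and it vanishes if $\tU\equiv0$. In each term produced by the chain rule, all the normalized derivatives of $\tU$ except possibly one are of order at most four, and are therefore bounded. Hence
\begin{equation}\label{eq:chain}
\begin{gathered}
[\tM^{(\beta)}]_{\bar\ell}\lesssim u_{|\beta|}\quad(|\beta|\le8),\qquad\|(\cT\tM)^{(\beta)}\|_{\bar\ell}\lesssim u_8+u'\quad(|\beta|\le7),\\
m^{-1}\la x\ra^{|\alpha'|}[N_\alpha]_{\bar\ell}\lesssim u_7,\qquad m^{-1}\la x\ra^{|\alpha'|}\|\cT N_\alpha\|_{\bar\ell}\lesssim u_8+u' .
\end{gathered}
\end{equation}

\subsection{The differentiated equations}

For $|\alpha|\le7$ let $H_\alpha=Z^\alpha R$. It is microscopic, and by \eqref{eq:f} it solves \eqref{eq:H} with $S'_\alpha=-Z^\alpha(E+\cT\tM)$. The other source is $S_0=L_J\tM-Q(R,R)$ if $\alpha=0$, and otherwise
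\begin{equation}\label{eq:S}
S_\alpha=\sum_{0<\beta\le\alpha}\binom\alpha\beta L_{Z^\beta(\bar G+\tM)}Z^{\alpha-\beta}R+\sum_{0<\beta<\alpha}\binom\alpha\beta Q(Z^\beta R,Z^{\alpha-\beta}R)+Z^\alpha(L_J\tM).
\end{equation}
For $|\alpha|=8$ the term $Z^\alpha\cT\tM$ would lose a derivative. We take instead
$$
H_\alpha=Z^\alpha R+\mathsf M'(U)Z^\alpha\tU=Z^\alpha f-N_\alpha .
$$
Because $\mathsf M'(U)Z^\alpha\tU\in\ker L_M$, we have $L_GH_\alpha=L_GZ^\alpha R+L_{J+R}(Z^\alpha\tM-N_\alpha)$. So $H_\alpha$ solves \eqref{eq:H} with $S'_\alpha=-Z^\alpha E-\cT N_\alpha$. The source $S_\alpha$ is given by \eqref{eq:S}, with $Z^\alpha\tM$ replaced by $N_\alpha$ in the two terms where it occurs. In all cases, $S_\alpha$ involves at most seven derivatives of $R$ and $\tU$.

\begin{lem}\label{lem:source}
Let $\mathcal B_n=\sum_{i<n}\cD_i+\cE\cD+\cK$. For $1\le|\alpha|\le8$ and $w\in\{w_\alpha,\underline w_\alpha\}$,
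$$
\cS_w(S_\alpha,S_\alpha')\lesssim\mathcal B_{|\alpha|}.
$$
For $\alpha=0$, we have $\cS_{\underline w_0}(S_0,S'_0)+\cS_{w_0}(L_J\tM,S_0')\lesssim\mathcal B_0$. Moreover,
\begin{equation}\label{eq:prod}
\int_0^t\!\!\int\nu[R^{(\beta)}]_{15}^2[R^{(\alpha-\beta)}]^2_{\omega^8w_\alpha}\dx\dd t'\lesssim\cE\cD\qquad\text{if }0<\beta\le\alpha,\ |\beta|\le7 .
\end{equation}
\end{lem}

\begin{proof}
We start with \eqref{eq:prod}. If $|\beta|\le4$, we use \eqref{eq:sob1} for the first factor and \eqref{eq:hier} for the second. If $|\beta|\ge5$, then $|\alpha-\beta|+3<|\alpha|$. The second factor is then bounded by \eqref{eq:sob2}, and the first is controlled by $\cD_{|\beta|}$.

The bounds for $S'_\alpha$ follow from Lemma~\ref{lem:app} and \eqref{eq:chain}. By \eqref{eq:norma}, a term $Q(Z^\beta g,Z^{\alpha-\beta}h)$ of $S_\alpha$ contributes
$$
\int_0^t\!\!\int\nu|Q(g^{(\beta)},h^{(\alpha-\beta)})|^2_{w,-*}\dx\dd t'
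$$
to $\cS_w$. We apply \eqref{eq:tamew} and consider the four kinds of terms.
\begin{itemize}[leftmargin=*]
\item The terms quadratic in $R$ in \eqref{eq:S} are bounded by \eqref{eq:prod}. For $Q(R,R)$ in $S_0$, with the weight $\underline w_0$, we use \eqref{eq:sob2}.
\item In the terms containing $\bar G$ and $R$, the first factor is bounded by Lemma~\ref{lem:app} and $R$ has fewer than $|\alpha|$ derivatives. By \eqref{eq:hier} they contribute $\lesssim\sum_{i<|\alpha|}\cD_i$.
\item The same argument applies to the terms containing $Z^\beta\tM$ and $R$ when $|\beta|\le6$. When $|\beta|\ge7$, $R$ has at most one derivative. The contribution is then $\lesssim\cE\cD$, by \eqref{eq:chain} and the second bound in \eqref{eq:sob2}.
\item By Lemma~\ref{lem:app} and \eqref{eq:chain}, the terms containing $J$ contribute
$$
\lesssim\int_0^t\!\!\int\frac{\nu\lambda}{(1+\theta)^6}u_7^2\dx\dd t'\lesssim\int\sup_{[0,t]}u_7^2\dx\lesssim\cK,
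$$
where we used $\partial_t\theta=\nu$, \eqref{eq:lambda1} and \eqref{eq:macro}.\qedhere
\end{itemize}
\end{proof}

\subsection{The a priori estimate}

\begin{prop}\label{prop:apriori}
If $\delta$ is small enough, then \eqref{eq:boot} implies $\cE(t)+\cD(t)\lesssim\eta$.
\end{prop}

\begin{proof}
\step{1}{Derivatives of order at most seven}
Let $|\alpha|=n\le7$. By \eqref{eq:lin2} and Lemma~\ref{lem:source},
\begin{equation}\label{eq:local}
\int_0^t\!\!\int\nu\la\cA R^{(\alpha)},R^{(\alpha)}\ra_{w_\alpha}\dx\dd t'\lesssim\int_0^t\!\!\int\nu\lambda\|R^{(\alpha)}\|_0^2\dx\dd t'\lesssim\mathcal B_n .
\end{equation}
We now estimate $H_\alpha=Z^\alpha R$ directly with the larger weight $w_\alpha$. We use Lemma~\ref{lem:poly} for the operator $\kappa L_{G-R}-\nu\cA$, estimate \eqref{eq:local} for $\nu\cA$, and Lemma~\ref{lem:source} with \eqref{eq:pair} for the sources.

If $\alpha\ne0$, there remains the term $\kappa L_RH_\alpha$. It is controlled by \eqref{eq:pert}, \eqref{eq:sob1} and \eqref{eq:prod} with $\beta=\alpha$. If $\alpha=0$, we use the equation in the form \eqref{eq:f}, and there remains $\kappa Q(R,R)$. By \eqref{eq:Q2},
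$$
\la Q(R^{(0)},R^{(0)}),R^{(0)}\ra_{w_0}\lesssim[R^{(0)}]_{15}|R^{(0)}|^2_{w_0,*},
$$
which is absorbed. In both cases we obtain
$$
\sum_{|\alpha|=n}\sup_{[0,t]}\int|R^{(\alpha)}|^2_{w_\alpha}\dx+\cD_n\lesssim\mathcal B_n .
$$
By induction on $n$, the left-hand side is $\lesssim\cE\cD+\cK$.

\step{2}{Derivatives of order eight}
For $|\alpha|=8$ we have $w_\alpha=\underline w_\alpha$. By \eqref{eq:lin1}, Lemma~\ref{lem:source} and Step~1,
$$
\sup_{[0,t]}\int\la x\ra^{p_\alpha}|H_\alpha|^2_{w^0_\alpha}\dd x\lesssim\mathcal B_8\lesssim\cE\cD+\cK .
$$

\step{3}{Conclusion}
For every $|\alpha|\le8$, the difference $Z^\alpha f-H_\alpha$ is either $Z^\alpha\tM$ or $N_\alpha$. It is controlled by \eqref{eq:macro} and \eqref{eq:chain}. Therefore
$$
\cE(t)+\cD(t)\lesssim\cE(t)\cD(t)+\eta+\int_0^t\cE\dd t' .
$$
The first term on the right is absorbed, and we conclude by Gr\"onwall's lemma since $t\le1$.
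\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Existence and uniqueness}\label{sec:existence}

We look for solutions $G=\bar G+f\ge0$ of \eqref{eq:G} with the following regularity for all $|\alpha|\le8$: the function $f^{(\alpha)}$ is continuous on $[0,T)$ with values in $L^2(w^0_\alpha\dd v\dx)$, and $\int|f^{(\alpha)}|^2_{w^0_\alpha,*}\dx$ is locally integrable on $[0,T)$. On compact subintervals, $\nu$ and $\lambda$ are bounded. Hence $\cE$ and $\cD$ are finite and continuous for such solutions.

Local existence follows from the usual scheme $\cT G_{n+1}=\kappa Q(G_n,G_{n+1})$, which preserves nonnegativity. It reads
$$
\cT f_{n+1}=\kappa\big(Q(\bar G,f_{n+1})+Q(f_n,f_{n+1})+Q(f_n,\bar G)\big)-E .
$$
After applying $Z^\alpha$, the leading parts of the three collision terms are estimated by \eqref{eq:garding}, \eqref{eq:Q2} and \eqref{eq:Q1} respectively. The other products are estimated by \eqref{eq:tamew} and \eqref{eq:hier}, as in the proof of \eqref{eq:prod}. Suppose that $f$ is small at the starting time. Then the iterates stay small on an interval whose length depends only on an upper bound for $\kappa$, and they converge in $L^2(\underline w_0^0\dd v\dx)$ after division by $m$. The smallness needed does not depend on $\kappa$, since it only serves to absorb $\kappa Q(f_n,f_{n+1})$ into the dissipation, which carries the same factor $\kappa$.

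By \eqref{eq:eta}, we can choose $A$ so large that Proposition~\ref{prop:apriori} improves \eqref{eq:boot} and keeps $f$ below the threshold for local existence. Since $f(0)=0$, a continuity argument yields a solution on $[0,T)$ with
\begin{equation}\label{eq:final}
\sup_{t<T}\big(\cE(t)+\cD(t)\big)\lesssim\eta .
\end{equation}

If $G'$ is another solution in the same class, then $h=G-G'$ solves $\cT h=\kappa(Q(G,h)+Q(h,G'))$. Take $w=\underline w^0_0$. By \eqref{eq:garding}, \eqref{eq:Q2} and \eqref{eq:Q1}, on compact time intervals,
$$
\la Q(G/m,h)+Q(h,G'/m),h\ra_w\le-c|h|_{w,*}^2+C|h|_w|h|_{w,*}.
$$
Gr\"onwall's lemma gives $h=0$.

The Sobolev embedding in $(x,v)$ shows that $G$ is a classical solution. With \eqref{eq:final} and Lemma~\ref{lem:app}, it also gives, for $|\beta|\le3$,
\begin{equation}\label{eq:point}
|\partial_x^\beta(G-M)|\lesssim m\lambda^{-1/2}\la v\ra^{-\ell},\qquad|\partial_x^\beta U|+|\partial_tU|\lesssim m,\qquad|\tU|\lesssim m\eta^{1/2}.
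\end{equation}

\subsection{The Euler limit}

Let $a\ge A$, so that the solution exists for every $\eps>0$. Let $\rho,u,\vartheta$ be the density, velocity and temperature of $G$, and put $Y^\eps=(\rho/m,u,\vartheta)$. This function is bounded in $W^{3,\infty}_x$, and it takes values in a fixed compact subset of $(0,\infty)\times\R^3\times(0,\infty)$. The conservation laws
$$
\partial_tU+\Div_x\int v\,\psi M\dd v=-\Div_x\int v\,\psi\,(G-M)\dd v
$$
form the Euler system with a source. In terms of $Y^\eps$ they become a symmetrizable hyperbolic system
$$
\partial_tY^\eps+\sum_iB_i(Y^\eps)\partial_{x_i}Y^\eps+B_0(Y^\eps)\nabla\log m=e^\eps .
$$
Since $\lambda\gtrsim\theta\ge mt/\eps$, estimate \eqref{eq:point} gives $|\partial_x^\beta e^\eps|\lesssim(\eps/mt)^{1/2}$ for $|\beta|\le2$.

We apply the $H^2$ energy estimate to $Y^\eps-Y^{\eps'}$ on truncated backward cones of unit size. On each of them $m$ is comparable to a constant, and the initial data agree. We obtain
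$$
|Y^\eps-Y^{\eps'}|\lesssim\big((\eps+\eps')/m\big)^{1/2}\qquad\text{on }[0,T)\times\R^3 .
$$
Hence $Y^\eps$ converges locally uniformly as $\eps\to0$. By the uniform bounds, the limit is a classical solution of the Euler system on $[0,T)$. If $M_E$ is its Maxwellian, then
\begin{equation}\label{eq:eulerG}
|G-M_E|\le|G-M|+|M-M_E|\lesssim(\eps m/t)^{1/2}\la v\ra^{-\ell}.
\end{equation}

\subsection{Return to the original variables}\label{sec:back}

We go back to the notation $(\tau,X,V)$ for the arguments of $G$. The interval $\tau\in[0,T)$ corresponds to $t\in[0,\infty)$, so $F$ is global. The bounds \eqref{eq:bounds} follow from \eqref{eq:point} and \eqref{eq:lambda1}.

The Euler system states that $\int\psi\,\cT M_E\dd v=0$, so it is preserved by the change of variables. The $L^1$ norm is preserved as well. Since $1/\tau=a+1/t$, and since $m^{1/2}$ is integrable for $k>6$, estimate \eqref{eq:eulerG} gives \eqref{eq:euler}. This proves (i).

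Finally, let $\gamma<-2$. By \eqref{eq:point}, $U(\tau,X)/m(X)$ converges uniformly as $\tau\to T$, at the rate $T-\tau\le(1+t)^{-1}$. Let $M_\infty(X,V)$ be the limiting Maxwellian, and put
$$
F_\infty(x,v)=M_\infty(v/a,\,v-ax).
$$
For each $v$, this is an isotropic Gaussian in $x$. At the point $(t,x+tv,v)$ we have $V=v-ax$ and $X=v/a-(T-\tau)V$. Therefore
$$
|F(t,x+tv,v)-F_\infty(x,v)|\lesssim m(X)\big(\lambda^{-1/2}+T-\tau\big)\la V\ra^{-\ell}.
$$
For fixed $a$ and $\eps$ the quantity $\theta_*$ is bounded, so $\lambda^{-1/2}\le C_{a,\eps}(1+m\Theta)^{-1}$. Moreover, $\Theta$ grows like $t^{-2-\gamma}$, with $0<-2-\gamma\le1$. This gives \eqref{eq:relax}, and the convergence in $L^1$ follows by dominated convergence in $(X,V)$.

It remains to compare $F_\infty$ with $F_*$. Since $G_{\rm fr}(T,v/a,v-ax)=F_{\rm in}(x,v)$, we have $F_*(x,v)=\bar M(T,v/a,v-ax)$. The bound on $F_\infty-F_*$ then follows from the last estimate in \eqref{eq:point} and from \eqref{eq:eta}. This proves (ii) and completes the proof of Theorem~\ref{theo:main}.\qed

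\end{document}
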